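\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage{microtype}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\Nop}{\mathcal N}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Znonneg}{\mathbb Z_{\ge0}}
\newcommand{\ee}{\mathbf e}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\init}{\operatorname{in}}

\title{Equivariant Schubert structure constants\\ are dually Lorentzian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
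\maketitle

\begin{abstract}
Robichaux, Yadav, and Yong conjectured that the structure constants of
equivariant Schubert calculus, written in the simple roots, have saturated
Newton polytopes.  We prove this in every Lie type by showing that they are
dually Lorentzian.  The same holds in equivariant quantum cohomology.  The
proof realizes each nonzero structure constant, up to a positive factor, as
the class of one irreducible subvariety of a maximal unipotent subgroup.  This
realization also proves the nonvanishing conjecture of the same authors and
gives defining inequalities for the Newton polytopes.  For restrictions of
Schubert classes to fixed points, we deduce a polynomial-time test for the
vanishing of a coefficient.
\end{abstract}

\section{Introduction}

Graham \cite{Graham} proved that the structure constants of the equivariant
cohomology of a flag variety are polynomials in the simple roots with
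nonnegative coefficients.  Robichaux, Yadav, and Yong \cite{RYY1,RYY2} asked
which of these coefficients are nonzero, and conjectured that the polynomials
have saturated Newton polytopes.  We derive their conjecture from a stronger
log-concavity property.

Let $G$ be a complex semisimple group of adjoint type and rank $n$.  Fix
opposite Borel subgroups $B,B^-$, put $T=B\cap B^-$, and let $U$ be the
unipotent radical of $B$.  Write $\alpha_1,\ldots,\alpha_n$ for the simple
roots and $s_1,\ldots,s_n$ for the simple reflections in the Weyl group $W$.
The Schubert varieties $X_w=\overline{BwB/B}$ and $X^w=\overline{B^-wB/B}$
have dimension and codimension $\ell(w)$, respectively.  We identify
$H_T^*(\mathrm{pt})$ with $\ZZ[\alpha_1,\ldots,\alpha_n]$ so that the origin
in a line of weight $\chi$ has class $\chi$.  The classes $\xi_w=[X^w]$ form a
basis of $H_T^*(G/B)$ over this ring, and the structure constants are given by
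\begin{equation}\label{eq:constants}
  \xi_u\xi_v=\sum_{w\in W}C_{u,v}^w\,\xi_w,
  \qquad
  C_{u,v}^w=\int_{X_w}\xi_u\xi_v .
\end{equation}
The polynomial $C_{u,v}^w$ is homogeneous of degree
$\ell(u)+\ell(v)-\ell(w)$, and it vanishes unless $u,v\le w$ in Bruhat order.
The structure constants of all partial flag varieties occur among the
$C_{u,v}^w$, as do the restrictions $\xi_v|_w=C_{w,v}^w$ to fixed points.
Anderson and Fulton \cite{AF} give an account of this theory.

Let $f=\sum_a c_a\alpha^a$ be a polynomial, where $a$ ranges over
$\Znonneg^n$, and let $\supp(f)=\{a:c_a\ne0\}$.  Following Monical, Tokcan,
and Yong \cite{MTY}, we say that $f$ has a \emph{saturated Newton polytope} if
every lattice point in the convex hull of $\supp(f)$ lies in $\supp(f)$.  Let
$\ee_i$ denote the $i$th unit vector.  A set $J\subseteq\ZZ^n$ is
\emph{$M$-convex} if for all $a,b\in J$ and all $i$ with $a_i>b_i$, some $j$
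with $a_j<b_j$ satisfies $a-\ee_i+\ee_j\in J$ and $b+\ee_i-\ee_j\in J$.  A
homogeneous polynomial with nonnegative coefficients is \emph{Lorentzian} in
the sense of Br\"and\'en and Huh \cite[Theorem~2.25]{BH} if its support is
$M$-convex and each of its iterated partial derivatives of degree two has at
most one positive eigenvalue.  We allow the zero polynomial.

Put $a!=a_1!\cdots a_n!$ and $\Nop(f)=\sum_a c_a\alpha^a/a!$.  If
$\kappa\in\Znonneg^n$ is a coordinatewise upper bound for $\supp(f)$, the
\emph{finite dual} of $f$ is
\begin{equation}\label{eq:dual}
  f^{\vee,\kappa}=\sum_a\frac{c_a}{(\kappa-a)!}\,x^{\kappa-a}.
\end{equation}
Ross, S\"u\ss, and Wannerer \cite[Definition~4.2 and Remark~4.3]{RSW} call a
homogeneous $f$ \emph{dually Lorentzian} if $f^{\vee,\kappa}$ is Lorentzian, a
condition that does not depend on $\kappa$.  We can now state the main
theorem.

\begin{theorem}\label{thm:main}
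For all $u,v,w\in W$, the polynomial $C_{u,v}^w$ is dually Lorentzian in
$\alpha_1,\ldots,\alpha_n$.  In particular, its support is $M$-convex, and it
has a saturated Newton polytope.
\end{theorem}

Results of this kind are known for the polynomials that represent Schubert
classes in type~$A$.  Huh, Matherne, M\'esz\'aros, and St.~Dizier
\cite[Theorem~6]{HMMSD} showed that Schubert polynomials are dually
Lorentzian.  Castillo, Cid-Ruiz, Mohammadi, and Monta\~no \cite{CCMM} proved
that double Schubert polynomials have saturated Newton polytopes, and
Cid-Ruiz, Li, and Matherne \cite{CLM} proved log-concavity for double
Richardson polynomials.  More recently, Zhang \cite{Zhang} and Nguyen-Dang
\cite{ND} showed that normalized skew Schur polynomials are Lorentzian, and
Nguyen-Dang and Wang \cite{NDW} did so for Schubert polynomials.  These
results do not yield Theorem~\ref{thm:main} by substitution, even in type~$A$.
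Localization expresses $C_{u,v}^w$ through such polynomials only as a sum of
rational functions with cancellation.

We obtain Theorem~\ref{thm:main} from a statement about arbitrary
$T$-varieties.  For a parabolic subgroup $P\supseteq B$, let $W^P$ be the set
of minimal coset representatives.  We keep the notation $X_w$, $X^w$, and
$\xi_w$ in $G/P$.

\begin{theorem}\label{thm:integral}
Let $M$ be an irreducible projective variety with an action of $T$, let
$f_1,\ldots,f_m\colon M\to G/P$ be equivariant morphisms, and let
$v_1,\ldots,v_m\in W^P$.  Then the equivariant integral
\[
  \int_M f_1^*\xi_{v_1}\cdots f_m^*\xi_{v_m}
\]
is dually Lorentzian in $\alpha_1,\ldots,\alpha_n$.
\end{theorem}

We follow Zhang \cite{Zhang} in aiming at the dually Lorentzian property.  One
step of the proof resembles his argument, which obtains a skew Schur
polynomial by setting variables equal to zero in a larger polynomial whose
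finite dual is a volume polynomial.  In his work the larger polynomial is a
Schubert polynomial.  Here it has to be constructed.  We translate the
Schubert varieties by all elements of $U$ at once and show that the resulting
incidence variety is irreducible.  A nonzero integral is therefore a multiple
of the class of a single irreducible subvariety of $U^m$.  Unipotent
translations were used by Anderson \cite{Anderson} to give a geometric proof
of Graham's theorem.  The additional point needed here is irreducibility.
Zhang goes on to pass from the finite dual to the normalization by rectangular
complementation.  That step has no counterpart in our setting, since
$\Nop(C_{u,v}^w)$ need not be Lorentzian (Example~\ref{ex:not-lorentzian}).

The same subvarieties control the vanishing of the structure constants.  The
next statement was also conjectured by Robichaux, Yadav, and Yong \cite{RYY1}.
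Its Grassmannian version goes back to Anderson, Richmond, and Yong \cite{ARY}.

\begin{theorem}\label{thm:nonvanishing}
Suppose that $C_{u,v}^w\ne0$.
\begin{enumerate}
\item[(i)] If $v<s_iv\le w$, then $C_{u,s_iv}^w\ne0$.
\item[(ii)] If $\ell(w)<\ell(u)+\ell(v)$, then there is an index $i$ such that
$s_iv<v$ and $C_{u,s_iv}^w\ne0$.
\end{enumerate}
\end{theorem}

In Section~\ref{sec:integrals} we discuss classes of subvarieties of
representations, construct the incidence variety, and prove
Theorem~\ref{thm:integral}.  Section~\ref{sec:main} applies the construction
to Richardson varieties and proves Theorem~\ref{thm:main}.  It also contains
the inequalities for the Newton polytope, the quantum version, and the
log-concavity of the coefficients.  Section~\ref{sec:nonvanishing} proves
Theorem~\ref{thm:nonvanishing} and determines the support of $\xi_v|_w$
combinatorially.

\section{Dually Lorentzian equivariant integrals}
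\label{sec:integrals}

We use two results of Br\"and\'en and Huh
\cite[Theorem~4.6 and Corollary~2.11]{BH}.  First, if $h_1,\ldots,h_r$ are nef
divisor classes on an irreducible projective variety $Y$, then the
\emph{volume polynomial}
\[
  \sum_{a_1+\cdots+a_r=\dim Y}\Bigl(\int_Y h^a\Bigr)\frac{x^a}{a!}
\]
is Lorentzian.  Second, partial derivatives of Lorentzian polynomials are
Lorentzian.

For $S\subseteq[n]=\{1,\ldots,n\}$, write $a(S)=\sum_{i\in S}a_i$.  Let
$J\subseteq\ZZ^n$ be a finite nonempty $M$-convex set, and put
$r(S)=\min_{a\in J}a(S)$.  Then $r$ is supermodular, and
\begin{equation}\label{eq:base}
  J=\{a\in\ZZ^n:\ a([n])=r([n])\text{ and }a(S)\ge r(S)
      \text{ for all }S\subseteq[n]\};
\end{equation}
see Murota \cite[Chapter~4]{Murota}.

Call a finite-dimensional representation $V$ of $T$ \emph{positive} if its
weights $\chi_1,\ldots,\chi_N$ are nonzero nonnegative combinations of the
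simple roots.  A closed $T$-stable subvariety $Z\subseteq V$ has a class
$[Z]\in H_T^*(V)=\ZZ[\alpha_1,\ldots,\alpha_n]$ of degree $\codim Z$.  The
following lemma is due to Cid-Ruiz, Li, and Matherne \cite{CLM}, who state it
in terms of Aluffi's covolume polynomials \cite{Aluffi}.  The $M$-convexity of
the support had been proved by Caminata, Cid-Ruiz, and Conca \cite{CCC}.  We
include a proof by specialization.

\begin{lemma}\label{lem:class}
Let $Z$ be an irreducible closed $T$-stable subvariety of a positive
representation $V$.  Then $[Z]$ is dually Lorentzian.
\end{lemma}

\begin{proof}
Put $c=\codim Z$, choose $k>c$, and let $\kappa=(k,\ldots,k)$.  Let $T$ act on
$\mathbb E=(\CC^{k+1}\setminus\{0\})^n$, with weight $\alpha_i$ on the $i$th
factor.  The action is free, with quotient $\Pi=(\PP^k)^n$.  Write
$h_1,\ldots,h_n$ for the hyperplane classes on $\Pi$.  The vector bundle
\[
  E=(\mathbb E\times V)/T=\bigoplus_{j=1}^N\mathcal O_\Pi(\chi_j)
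\]
is globally generated because $V$ is positive.  Its subvariety
$Z_\Pi=(\mathbb E\times Z)/T$ is irreducible of codimension $c$.  By the
definition of equivariant classes \cite{EG}, the class of $Z_\Pi$ is
$[Z](h_1,\ldots,h_n)$.

Let $H=H^0(\Pi,E)$ and $e=\dim H$.  Evaluation is a surjection of vector
bundles $\Pi\times H\to E$.  Hence the preimage of $Z_\Pi$ is irreducible of
codimension $c$ and has the same class.  Let $Z'$ be its closure in
$\Pi\times\PP^e$, where $\PP^e$ is the projective completion of $H$.  If
$\eta$ is the hyperplane class of $\PP^e$, then
$[Z']=F(h_1,\ldots,h_n,\eta)$ for a unique polynomial $F$ with exponents
bounded by $(\kappa,e)$.  The class $\eta$ restricts to zero on $\Pi\times H$,
and $k>c$, so
\begin{equation}\label{eq:specialization}
  [Z]=F(\alpha_1,\ldots,\alpha_n,0).
\end{equation}

The only monomial with nonzero integral over $\Pi\times\PP^e$ is
$h^\kappa\eta^e$.  Therefore $F^{\vee,(\kappa,e)}$ is the volume polynomial of
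$Z'$ with respect to $h_1,\ldots,h_n,\eta$, and it is Lorentzian.  By
\eqref{eq:dual} and \eqref{eq:specialization}, its $e$th derivative in the
last variable is $[Z]^{\vee,\kappa}$, which is thus Lorentzian as well.
\end{proof}

For $S\subseteq[n]$, let $V_S$ be the sum of the weight spaces of $V$ whose
weights involve only the roots $\alpha_i$ with $i\in S$.  Let
$\pi_S\colon V\to V_S$ be the equivariant projection.

\begin{lemma}\label{lem:support}
In the situation of Lemma~\ref{lem:class}, we have $[Z]\ne0$ and
\[
  \min_{a\in\supp[Z]}a(S)=\dim V_S-\dim\pi_S(Z)
  \qquad(S\subseteq[n]).
\]
\end{lemma}

\begin{proof}
Let $z_1,\ldots,z_N$ be coordinates corresponding to the weights
$\chi_1,\ldots,\chi_N$, and let $I$ be the ideal of $Z$.  Call $K\subseteq[N]$
a \emph{basis} if the functions $z_j$, $j\in K$, form a transcendence basis of
$\CC(Z)$.  The class $[Z]$ is the multidegree of $I$.  Multidegrees are
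additive and are unchanged by passing to an initial ideal
\cite[Section~8.5]{MS}.  Thus every term order gives an expansion
\begin{equation}\label{eq:groebner}
  [Z]=\sum_K m_K\prod_{j\notin K}\chi_j,
  \qquad m_K\ge1,
\end{equation}
where $K$ ranges over the sets of size $\dim Z$ for which $\init(I)$ contains
no monomial in the variables $z_j$, $j\in K$.  For such a set we have
$I\cap\CC[z_j:j\in K]=0$, so $K$ is a basis.  Conversely, a given basis $K$
occurs in \eqref{eq:groebner} when the term order eliminates the variables
outside $K$.  There is no cancellation in \eqref{eq:groebner}.  Hence
$\supp[Z]$ is the union, over all bases $K$, of the supports of
$\prod_{j\notin K}\chi_j$.  In particular, it is nonempty.

On the support of this product, the least value of $a(S)$ is the number of
indices $j\notin K$ for which $\chi_j$ is a weight of $V_S$.  A basis contains
at most $\dim\pi_S(Z)$ coordinates of $V_S$.  This bound is attained, since an
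algebraically independent set of coordinates extends to a basis.  The formula
follows.
\end{proof}

Let $T$ act on $U$ by conjugation.  The logarithm identifies $U$ equivariantly
with its Lie algebra $\mathfrak u$, whose weights are the positive roots.  In
this way we regard $U$ and its powers as positive representations.

For $y\in W^P$, we also write $y$ for the point $yP/P$, and we put
$X_y^\circ=U\cdot y$.  Richardson \cite{Richardson} proved that $X^v\cap X_y$
is irreducible of dimension $\ell(y)-\ell(v)$ if $v\le y$, and empty
otherwise.  The same is then true of its open subset $X^v\cap X_y^\circ$,
which contains $y$ when $v\le y$.  A closed subgroup of $U$ acts simply
transitively on $X_y^\circ$, so there is a morphism
$\sigma_y\colon X_y^\circ\to U$ with $\sigma_y(x)\cdot y=x$.  Define
\[
  A_{v,y}=\{g\in U:g\cdot y\in X^v\}.
\]

\begin{lemma}\label{lem:fiber}
The set $A_{v,y}$ is irreducible of codimension $\ell(v)$ in $U$ if $v\le y$,
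and it is empty otherwise.
\end{lemma}

\begin{proof}
Let $U(y)$ be the stabilizer of $y$ in $U$.  It is connected, being a closed
subgroup of a complex unipotent group.  The map
$g\mapsto\bigl(g\cdot y,\ \sigma_y(g\cdot y)^{-1}g\bigr)$ is an isomorphism
from $U$ to $X_y^\circ\times U(y)$, and it carries $A_{v,y}$ onto
$(X^v\cap X_y^\circ)\times U(y)$.
\end{proof}

\begin{proposition}\label{prop:realization}
With the notation of Theorem~\ref{thm:integral}, put
\[
  Y=\{(g_1,\ldots,g_m,p)\in U^m\times M:
       f_k(p)\in g_kX^{v_k}\text{ for }1\le k\le m\},
\]
and let $Z$ be the image of $Y$ in $U^m$.  Then $Y$ is either empty or
irreducible of dimension
\[
  \delta=m\dim U+\dim M-\ell(v_1)-\cdots-\ell(v_m).
\]
If $Y\ne\varnothing$ and $\dim Z=\delta$, then
$\int_M f_1^*\xi_{v_1}\cdots f_m^*\xi_{v_m}$ is a positive integer multiple of
$[Z]$.  Otherwise the integral is zero.
\end{proposition}

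\begin{proof}
The set $Y$ is the preimage of $X^{v_1}\times\cdots\times X^{v_m}$ under the
morphism
\[
  \Phi\colon U^m\times M\longrightarrow(G/P)^m,
  \qquad
  \Phi(g_1,\ldots,g_m,p)=\bigl(g_1^{-1}f_1(p),\ldots,g_m^{-1}f_m(p)\bigr).
\]
Since $T$ acts on $U$ by conjugation, $\Phi$ is equivariant.  Since the target
is smooth and the source is irreducible, every irreducible component of $Y$
has dimension at least $\delta$.

For $\mathbf y=(y_1,\ldots,y_m)\in(W^P)^m$, put
$M_{\mathbf y}=\bigcap_k f_k^{-1}(X_{y_k}^\circ)$.  These finitely many
locally closed sets partition $M$.  Exactly one of them is dense.  It is open
and irreducible, and all the others have smaller dimension.  The change of
variables $g_k\mapsto g_k^{-1}\sigma_{y_k}(f_k(p))$ gives an isomorphism
\begin{equation}\label{eq:strata}
  Y\cap(U^m\times M_{\mathbf y})\ \cong\
  A_{v_1,y_1}\times\cdots\times A_{v_m,y_m}\times M_{\mathbf y}.
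\end{equation}
By Lemma~\ref{lem:fiber}, the part of $Y$ over the dense stratum is empty or
irreducible of dimension $\delta$.  The remaining parts have dimension less
than $\delta$, so their union contains no component of $Y$.  Hence $Y$ is the
closure of the part over the dense stratum.  This proves the first assertion.

Put $\gamma=f_1^*\xi_{v_1}\cdots f_m^*\xi_{v_m}$, and let $q$ and $\pi$ be the
projections of $U^m\times M$ to $M$ and $U^m$.  As $U^m$ is a representation,
restriction to $\{1\}\times M$ is an isomorphism in equivariant cohomology,
with inverse $q^*$.  On $\{1\}\times M$ the map $\Phi$ equals
$(f_1,\ldots,f_m)$.  Consequently,
\[
  \Phi^*(\xi_{v_1}\times\cdots\times\xi_{v_m})=q^*\gamma .
\]
The cap product of the left side with $[U^m\times M]$ is represented by a
$\delta$-dimensional cycle supported on $Y$.  If $Y$ is empty, this cycle is
zero.  If not, then $Y$ is the only component of the intersection, and it has
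the expected dimension.  Its intersection multiplicity $\mu$ is then positive,
by \cite[Proposition~7.1 and Section~8.1]{Fulton} applied to the mixing spaces
of \cite{EG}.  Thus $q^*\gamma\cap[U^m\times M]=\mu[Y]$.

Now push forward along the proper map $\pi$.  The class
$q^*\gamma\cap[U^m\times M]$ is sent to $(\int_M\gamma)[U^m]$.  The class
$[Y]$ is sent to $\deg(Y/Z)\,[Z]$ if $\dim Z=\delta$, and to zero if
$\dim Z<\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:integral}]
We may assume that the integral is nonzero.  By
Proposition~\ref{prop:realization}, it is a positive multiple of $[Z]$, where
$Z$ is the image of the irreducible $T$-variety $Y$ under a proper equivariant
map.  Thus $Z$ is an irreducible closed $T$-stable subvariety of the positive
representation $U^m$, and Lemma~\ref{lem:class} applies.
\end{proof}

\section{Richardson varieties and the main theorem}
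\label{sec:main}

From now on we work in $G/B$, except in Corollary~\ref{cor:quantum}.  For
$u,v,w\in W$, define
\[
  Z_{u,v}^w=\{g\in U:\ X^u\cap X_w\cap gX^v\ne\varnothing\}.
\]

\begin{proposition}\label{prop:constants}
Let $u,v\le w$, and put $d=\ell(u)+\ell(v)-\ell(w)$.  Then $Z_{u,v}^w$ is an
irreducible closed $T$-stable subvariety of $U$ of codimension at least $d$,
and
\begin{equation}\label{eq:product}
  Z_{u,v}^w=\overline{A_{u,w}\,A_{v,w}^{-1}} .
\end{equation}
Moreover, $C_{u,v}^w\ne0$ if and only if $\codim Z_{u,v}^w=d$.  In that case
$C_{u,v}^w$ is a positive integer multiple of $[Z_{u,v}^w]$.
\end{proposition}

\begin{proof}
The Richardson variety $M=X^u\cap X_w$ is irreducible and has class
$\xi_u\cap[X_w]$.  By \eqref{eq:constants},
\begin{equation}\label{eq:richardson}
  C_{u,v}^w=\int_M\xi_v .
\end{equation}
Apply Proposition~\ref{prop:realization} to the inclusion of $M$ in $G/B$.
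The dense stratum of $M$ is $X^u\cap X_w^\circ$.  Since $v\le w$, the part of
$Y$ over this stratum is nonempty.  Hence $Y$ is irreducible of dimension
$\dim U-d$, and its image is $Z_{u,v}^w$.  This gives every assertion except
\eqref{eq:product}.

An element $g$ is in the image of the dense part of $Y$ precisely when some
$a\in A_{u,w}$ satisfies $g^{-1}a\cdot w\in X^v$.  This says that
$g\in A_{u,w}A_{v,w}^{-1}$, and \eqref{eq:product} follows by taking closures.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume that $C_{u,v}^w\ne0$, so that $u,v\le w$.  By \eqref{eq:richardson} and
Theorem~\ref{thm:integral}, the polynomial $C_{u,v}^w$ is dually Lorentzian.
The support of its finite dual is therefore $M$-convex.  The reflection
$a\mapsto\kappa-a$ preserves $M$-convexity, so $\supp(C_{u,v}^w)$ is
$M$-convex.  By \eqref{eq:base}, this support is the set of all lattice points
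of a convex polytope.
\end{proof}

Combining \eqref{eq:base} with Lemma~\ref{lem:support} and
Proposition~\ref{prop:constants}, we obtain inequalities for the support.
Here $\mathfrak u_S$ is the span of the positive root spaces of the Levi
subalgebra with simple roots $\alpha_i$, $i\in S$.

\begin{corollary}\label{cor:inequalities}
Suppose that $C_{u,v}^w\ne0$.  The monomial $\alpha^a$ occurs in $C_{u,v}^w$
if and only if $a([n])=\ell(u)+\ell(v)-\ell(w)$ and
\[
  a(S)\ge\dim\mathfrak u_S-\dim\pi_S(Z_{u,v}^w)
  \qquad\text{for all }S\subseteq[n].
\]
\end{corollary}

The next example shows that the finite dual in Theorem~\ref{thm:main} cannot
be replaced by the normalization.

\begin{example}\label{ex:not-lorentzian}
In type $A_{2m}$, let $v=s_{m+1}s_m$, and let $w$ have one-line notation
$(m+2,\ldots,2m+1,1,\ldots,m+1)$.  Write $\alpha_i=t_{i+1}-t_i$.  The
quadratic form $C_{w,v}^w=\xi_v|_w$ is the double Schubert polynomial
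$\mathfrak S_v(x;t)$ evaluated at $x_i=t_{w(i)}$.  Set
$\alpha_1=\cdots=\alpha_m=0$, taking $t_1=\cdots=t_{m+1}=0$.  What remains is
the complete symmetric polynomial of degree two in $t_{m+2},\ldots,t_{2m+1}$.
With $z_i=\alpha_{2m+1-i}$, it equals
\[
  \sum_{i=1}^m\binom{i+1}{2}z_i^2+\sum_{1\le i<j\le m}i(j+1)\,z_iz_j .
\]
Take the Hessian of its normalization, and divide the $i$th row and the $i$th
column by $i$.  The resulting symmetric matrix $Q$ has entries
\[
  Q_{ii}=\frac12\Bigl(1+\frac1i\Bigr),
  \qquad
  Q_{ij}=1+\frac1j\quad(i<j).
\]
Now let $m=30$, $p=\ee_1+\ee_2$, and $q=(\ee_{16}+\cdots+\ee_{30})/15$.  Then
\[
  Q(p,p)=\frac{19}{4},
  \qquad
  Q(q,q)>\frac{29}{30},
  \qquad
  0<Q(p,q)\le\frac{17}{8}.
\]
Since $\frac{19}{4}\cdot\frac{29}{30}>(\frac{17}{8})^2$, the form $Q$ is
positive definite on a plane.  Hence the Hessian of $\Nop(C_{w,v}^w)$ has at
least two positive eigenvalues, and $\Nop(C_{w,v}^w)$ is not Lorentzian.
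\end{example}

Theorem~\ref{thm:integral} also applies to spaces of curves.  For an effective
class $\beta\in H_2(G/P)$, let $\overline M$ be the moduli space of
three-pointed stable maps of genus zero and class $\beta$ to $G/P$.  The
structure constants of equivariant quantum cohomology are
\[
  C_{u,v}^{w,\beta}=\int_{\overline M}
  \mathrm{ev}_1^*\xi_u\cdot\mathrm{ev}_2^*\xi_v\cdot\mathrm{ev}_3^*[X_w]
  \qquad(u,v,w\in W^P).
\]
Mihalcea \cite{Mihalcea} proved that their coefficients are nonnegative.

\begin{corollary}\label{cor:quantum}
Every $C_{u,v}^{w,\beta}$ is dually Lorentzian in the simple roots and has a
saturated Newton polytope.
\end{corollary}

\begin{proof}
Thomsen \cite{Thomsen} and Kim and Pandharipande \cite{KP} proved that the
projective variety $\overline M$ is irreducible.  The map $\mathrm{ev}_3$ is
$G$-equivariant, so it identifies $\overline M$ with the Zariski locally
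trivial bundle $G\times^PF$, where $F$ is the fiber over the base point.  The
connected group $P$ preserves every irreducible component $F'$ of $F$, and the
closed sets $G\times^PF'$ cover $\overline M$.  Hence $F$ is irreducible.  It
follows that $M=\mathrm{ev}_3^{-1}(X_w)$ is an irreducible projective
$T$-variety with class $\mathrm{ev}_3^*[X_w]\cap[\overline M]$.  Thus
$C_{u,v}^{w,\beta}=\int_M\mathrm{ev}_1^*\xi_u\cdot\mathrm{ev}_2^*\xi_v$, which
is dually Lorentzian by Theorem~\ref{thm:integral}.  Saturation follows as in
the proof of Theorem~\ref{thm:main}.
\end{proof}

The dually Lorentzian property also constrains the sizes of the coefficients.

\begin{corollary}\label{cor:logconcave}
Let $\sum_a c_a\alpha^a$ be one of the polynomials $C_{u,v}^w$ or
$C_{u,v}^{w,\beta}$.  For distinct $i,j\in[n]$ and $a\in\Znonneg^n$ with
$a_i,a_j\ge1$, we have
\[
  c_a^2\ge c_{a+\ee_i-\ee_j}\,c_{a-\ee_i+\ee_j}.
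\]
\end{corollary}

\begin{proof}
Br\"and\'en and Huh \cite[Proposition~4.4]{BH} show that a Lorentzian
polynomial $\sum_b c'_bx^b/b!$ satisfies
$(c'_b)^2\ge c'_{b+\ee_i-\ee_j}c'_{b-\ee_i+\ee_j}$.  Apply this to the finite
dual \eqref{eq:dual}, with $\kappa$ large and $b=\kappa-a$.
\end{proof}

\section{Nonvanishing and restrictions to fixed points}
\label{sec:nonvanishing}

Let $U_i\subseteq U$ be the root subgroup of $\alpha_i$.  If $v<s_iv$, then
$X^v$ is stable under the minimal parabolic subgroup $B^-\cup B^-s_iB^-$, and
in particular under $U_i$.  Hence
\begin{equation}\label{eq:stable}
  Z_{u,v}^w\,U_i=Z_{u,v}^w
  \qquad\text{if }v<s_iv .
\end{equation}

\begin{lemma}\label{lem:sweep}
If $u\le w$ and $v<s_iv\le w$, then
$Z_{u,v}^w=\overline{Z_{u,s_iv}^w\,U_i}$.
\end{lemma}

\begin{proof}
Put $R=X^v\cap X_w^\circ$ and $R'=X^{s_iv}\cap X_w^\circ$.  Then $R$ is
irreducible and $U_i$-stable, and $R'$ is an irreducible closed subset of
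codimension one in $R$.  Suppose that $R'$ were $U_i$-stable.  Then so would
be its closure $X^{s_iv}\cap X_w$, which contains the point $s_iv$.  The
closure of the orbit $U_i\cdot s_iv$ contains the point $v$, because $v<s_iv$.
This contradicts $v\notin X^{s_iv}$.  Therefore $U_iR'$ is dense in $R$.

By the product decomposition in the proof of Lemma~\ref{lem:fiber}, the set
$U_iA_{s_iv,w}$ is dense in $A_{v,w}$.  Now \eqref{eq:product} gives
\[
  Z_{u,v}^w
  =\overline{A_{u,w}\,A_{s_iv,w}^{-1}\,U_i}
  =\overline{Z_{u,s_iv}^w\,U_i}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nonvanishing}]
Put $d=\ell(u)+\ell(v)-\ell(w)$ and $Z=Z_{u,v}^w$.  We have $u,v\le w$, and
$\codim Z=d$ by Proposition~\ref{prop:constants}.

For (i), Lemma~\ref{lem:sweep} shows that $\dim Z\le\dim Z_{u,s_iv}^w+1$.
Thus $Z_{u,s_iv}^w$ has codimension at most $d+1$.  By
Proposition~\ref{prop:constants}, the codimension is exactly $d+1$, and
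$C_{u,s_iv}^w\ne0$.

For (ii), we have $d>0$, so $Z$ is a nonempty proper subset of $U$.  The
subgroups $U_1,\ldots,U_n$ generate $U$.  Hence $ZU_i\ne Z$ for some $i$, and
$s_iv<v$ by \eqref{eq:stable}.  Applied to the pair $s_iv<v$,
Lemma~\ref{lem:sweep} gives $Z_{u,s_iv}^w=\overline{ZU_i}$.  This irreducible
variety strictly contains $Z$ and has dimension at most $\dim Z+1$.  Its
codimension is therefore $d-1$, and $C_{u,s_iv}^w\ne0$ by
Proposition~\ref{prop:constants}.
\end{proof}

Robichaux, Yadav, and Yong \cite{RYY1} also raised the question of how hard it
is to decide whether a given monomial occurs in $\xi_v|_w$.  We answer it by
computing the bounds of Corollary~\ref{cor:inequalities} in this case.  Fix a
reduced expression $w=s_{i_1}\cdots s_{i_l}$, and put
$\beta_j=s_{i_1}\cdots s_{i_{j-1}}(\alpha_{i_j})$.  The formula of Andersen,
Jantzen, and Soergel \cite{AJS} and Billey \cite{Billey} states that
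\begin{equation}\label{eq:billey}
  \xi_v|_w=\sum_J\prod_{j\in J}\beta_j,
\end{equation}
where $J\subseteq[l]$ ranges over the positions of the subwords that are
reduced expressions for $v$.

For $S\subseteq[n]$, let $W_S$ be the subgroup generated by the $s_i$ with
$i\in S$.  Write $w=w_Sw^S$, where $w_S\in W_S$ and $w^S$ is the shortest
element of $W_Sw$.  Let $x\triangleleft s_i$ denote the shorter of $x$ and
$xs_i$.  Choose a reduced expression $w^S=s_{j_1}\cdots s_{j_k}$, and define
\[
  v_S=(\cdots((v\triangleleft s_{j_k})\triangleleft s_{j_{k-1}})\cdots)
      \triangleleft s_{j_1}.
\]

\begin{corollary}\label{cor:restriction}
Let $v\le w$.  The monomial $\alpha^a$ occurs in $\xi_v|_w$ if and only if
\[
  a([n])=\ell(v)
  \qquad\text{and}\qquad
  a(S)\ge\ell(v_S)\quad\text{for all }S\subseteq[n].
\]
Given the Cartan matrix, reduced expressions for arbitrary $v,w\in W$, and
$a\in\Znonneg^n$, one can decide in deterministic polynomial time whether
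$\alpha^a$ occurs in $\xi_v|_w$.
\end{corollary}

\begin{proof}
By the lifting property of Bruhat order, $x\le x'$ implies both
$x\triangleleft s_i\le x'$ and $x\triangleleft s_i\le x's_i$.  Induction along
the expression for $w^S$ then gives
\begin{equation}\label{eq:minimal}
  v_S\le vy^{-1}\qquad\text{for every }y\le w^S.
\end{equation}
The letters removed in forming $v_S$ make up a subword of that expression.
Hence
\begin{equation}\label{eq:factor}
  v=v_S\,y_0,\qquad y_0\le w^S,\qquad \ell(v)=\ell(v_S)+\ell(y_0)
\end{equation}
for some $y_0$.  Neither \eqref{eq:minimal} nor \eqref{eq:factor} uses the
assumption $v\le w$.

Now let $v\le w$.  By Theorem~\ref{thm:main} and \eqref{eq:base}, the first
assertion amounts to the equality $r(S)=\ell(v_S)$, where $r(S)$ is the least
value of $a(S)$ on $\supp(\xi_v|_w)$.  In \eqref{eq:billey}, use a reduced
expression for $w_S$ followed by one for $w^S$.  The first $\ell(w_S)$ roots
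$\beta_j$ lie in the span of the $\alpha_i$ with $i\in S$.  The remaining ones
do not, because $w^S$ is minimal in its coset and $w_S$ preserves that span.
Therefore $r(S)$ is the least value of $\ell(x)$ over all factorizations
\[
  v=xy,\qquad x\le w_S,\qquad y\le w^S,\qquad \ell(v)=\ell(x)+\ell(y).
\]
At least one such factorization exists, and each satisfies $v_S\le x\le w_S$
by \eqref{eq:minimal}.  Thus \eqref{eq:factor} is one of them, and it attains
the minimum.  This proves that $r(S)=\ell(v_S)$.

For the algorithm, represent elements of $W$ by their matrices on the root
lattice.  The entries are bounded, lengths are at most $2n^2$, and descents
are read from the signs of roots.  Hence $v_S$ can be computed in polynomial
time for any given $S$.  By \eqref{eq:minimal} and \eqref{eq:factor}, we have
$v\le w$ exactly when $v_\varnothing$ is the identity.  If this fails, or if
$a([n])\ne\ell(v)$, the monomial does not occur.  Otherwise it occurs exactly
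when the function $S\mapsto a(S)-\ell(v_S)$ is nonnegative.  This function is
submodular because $r$ is supermodular.  Its minimum can therefore be found in
polynomial time, for instance by the algorithm of Schrijver \cite{Schrijver}.
\end{proof}

\end{document}
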